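\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\dbars}[1]{\left\lVert#1\right\rVert}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bj}{\mathbf{j}}

\title{An explicit rate in Mahler's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mahler's problem concerns how close the Mahler measure of a polynomial with $\pm1$ coefficients can come to its $L_2$ norm.
Turyn polynomials and their generalizations give the limiting ratios $0.951$ and $0.954$, and a recent qualitative theorem of OpenAI shows that the ratio can tend to $1$.
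We prove that for every large length $n$ the ratio can be made at least $1-\exp(-c(\log n)^{1/4})$, where $c>0$ is absolute.
The same polynomials satisfy a bound of this form for every fixed $L_q$ norm with $q$ finite, and their merit factor is at least $\exp(c(\log n)^{1/4})$.
The construction combines shifted Legendre sequences, partial spreads and quadratic phases.
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Write $e(u)=e^{2\pi iu}$.
For a polynomial $f$ and $q>0$, put
\[
\dbars{f}_q=\left(\int_0^1\abs{f(e(u))}^q du\right)^{1/q},\qquad
M(f)=\exp\int_0^1\log\abs{f(e(u))}\,du.
\]
Let $\mathfrak L_n$ be the set of \textit{Littlewood polynomials} of length $n$: those of degree $n-1$ with all coefficients $\pm1$.
Each $f\in\mathfrak L_n$ satisfies $M(f)\leq\dbars f_1\leq\dbars f_2=\sqrt n$.
The problems of Mahler \cite{Mahler,Borwein} and Newman \cite{Newman} ask how close $M(f)/\sqrt n$ and $\dbars f_1/\sqrt n$ can be to $1$.

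For complex coefficients of modulus $1$, Mahler's question was answered in two stages.
Fielding \cite{Fielding} showed that the best ratio tends to $1$, and Beller and Newman \cite{BN} then supplied a rate.

For Littlewood polynomials, progress first came from special families.
Erd\'elyi \cite{Erdelyi} found the limit $\sqrt{2/e}=0.857\ldots$ for the Rudin--Shapiro polynomials.
Building on work of Klurman, Lamzouri and Munsch \cite{KLM}, Mossinghoff \cite{Moss} determined the limiting normalized Mahler measure and $L_q$ norms of the Turyn polynomials $\sum_{j<p}\leg{j+t}{p}x^j$.
For $t\approx p/4$ his numerical values are $0.951$ in Mahler's problem and $0.9775$ in Newman's.
Bober, Klurman and Shala \cite{BKS} raised these to $0.954$ and $0.9783$.
In 2026, OpenAI proved that the least supremum norm in $\mathfrak L_n$ is $(1+o(1))\sqrt n$ \cite{OAI1}, and then that ultraflat Littlewood polynomials exist \cite{OAI2}.
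The best ratios in both problems therefore tend to $1$.
These results are qualitative and assert no rate of convergence.

In this article we obtain a rate.
There is an effective absolute constant $c>0$ such that, for all large $n$,
\begin{equation}\label{eqnHeadline}
\max_{f\in\mathfrak L_n}\frac{M(f)}{\sqrt n}\geq 1-\exp\bigl(-c(\log n)^{1/4}\bigr).
\end{equation}
The same bound follows in Newman's problem.

Our polynomials are also flat in $L_q$ for each finite $q>2$.
The case $q=4$ is Golay's problem on the \textit{merit factor} $n^2/(\dbars f_4^4-n^2)$.
Generalized Turyn polynomials have limiting merit factor up to $6.34\ldots$ \cite{JKS}, and the largest merit factor tends to infinity by \cite{OAI1}.
We show that it is at least $\exp(c(\log n)^{1/4})$.
We do not obtain ultraflatness, so our result does not contain those of \cite{OAI1,OAI2}.

The proof uses no theorem from \cite{OAI1,OAI2}, but it takes two ideas from \cite{OAI1}.
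One is to find coefficients in $[-1,1]$ with nearly full mean square and round them at the end.
The other is to approach $\pm1$ by repeatedly adding a cosine in a new variable.
The use of quadratic phases and of random corrections goes back to Littlewood \cite{Littlewood}, K\"orner \cite{Korner} and Kahane \cite{Kahane}; see also \cite{BB}.

In \cite{OAI1}, each Fourier mode is given the correct height by means of an auxiliary variable of its own, and the modes are kept apart by a hypergraph matching.
We replace both steps.
Heights are adjusted for a whole generation of modes at once, using shifted Legendre sequences.
This yields functions whose spectrum is flat provided that some auxiliary finite variables are available.
We arrange many such functions in a cycle, and let each use residues of the arguments of the others as its auxiliary variables.
Two pieces of the resulting spectrum can overlap only if a long composition of random maps fails to merge two points.
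This is exponentially unlikely, as in the coalescence arguments familiar from Markov chains \cite{PW}.

Section~\ref{secProperties} computes the Fourier transforms of our three building blocks.
Section~\ref{secResults} states the main results, which are proved in Sections~\ref{secProofReal} and~\ref{secProofLW}.
Section~\ref{secFuture} describes what remains open.

\section{Properties of the building blocks}\label{secProperties}

Throughout, $m$ is a sufficiently large integer, $\delta=2^{-m}$, and implied constants are absolute.
We normalize Fourier transforms on $\R^d$, on a set $W=\{0,\ldots,K-1\}$, and on a finite abelian group $G$, respectively, by
\[
\int f(u)e(-\omega\cdot u)\,du,\qquad
\frac1{\sqrt K}\sum_{w\in W}f(w)e(-\beta w),\qquad
\frac1{\sqrt{\abs G}}\sum_{a\in G}f(a)\overline{\alpha(a)}.
\]
Here $\beta\in\R/\Z$ and $\alpha$ is a character of $G$.
On a product we transform in every variable.
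For a prime $s$, we identify $\alpha\in\F_s^d$ with the character $a\mapsto e(\alpha\cdot a/s)$.

The first lemma is a variant of Dillon's construction of bent functions from partial spreads \cite{Dillon}.

\begin{lemma}\label{lemSpread}
Let $G=\F_s^{2k}\times\F_p^2$ with $s$ and $p$ prime, and let $\Gamma$ be a finite abelian group with $\abs\Gamma\leq\delta\min(s^k,p)$.
There are sets $E,E^*\subseteq G$, each of density at least $1-2\delta$, and a map $Y:E\to\Gamma$, such that for every nontrivial character $\gamma$ of $\Gamma$ the transform of $\one_E\,\gamma(Y)$ has modulus $\one_{E^*}$.
\end{lemma}

\begin{proof}
First replace $G$ by the plane over a field of order $Q\in\{s^k,p\}$.
Among its $Q+1$ lines through $0$, assign each element of $\Gamma$ to exactly $\lfloor(Q+1)/\abs\Gamma\rfloor$ lines, using each line at most once.
Let $E$ consist of the nonzero points on the lines used, and let $Y$ be the assigned value.
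Then $E$ has density at least $1-\delta$.
Since $\sum_L\gamma(Y(L))=0$, where $L$ runs over the lines used, we have
\[
\one_E\,\gamma(Y)=\sum_L\gamma(Y(L))\one_L.
\]
The transform of $\one_L$ is the indicator of the annihilator of $L$.
These annihilators have order $Q$ and meet pairwise only in $0$, so we may take $E^*$ to be their union with $0$ removed.
For $G$, take the products of the sets obtained for the two planes, and the sum of the two maps.
\end{proof}

Next we consider a Legendre sequence whose shift depends on further variables.
Let $s$ be an odd prime and $W=\{0,\ldots,K-1\}$ with $1\leq K\leq s$.
Call $\theta\in\F_s^2$ \textit{free} if it lies on none of the lines $\F_s(1,w)$ with $w\in W$.
The proportion of free vectors is
\begin{equation}\label{eqnFree}
1-\frac Ks+\frac{K-1}{s^2}.
\end{equation}

\begin{lemma}\label{lemLegendre}
In Lemma~\ref{lemSpread}, suppose that $\F_s$ is a direct factor of $\Gamma$, and let $Y'$ be the corresponding component of $Y$.
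On $W\times\F_s^2\times G$ define
\[
b(w,t,a)=\one_E(a)\leg{(1,w)\cdot t+Y'(a)}{s}.
\]
Then $\lvert\widehat b(\beta,\theta,\alpha)\rvert=\sqrt{s/K}$ if $\theta$ is neither zero nor free and $\alpha\in E^*$.
Otherwise $\widehat b(\beta,\theta,\alpha)=0$.
\end{lemma}

\begin{proof}
By Gauss' formula, $\leg\tau s=s^{-1/2}\sum_{l\neq0}\epsilon_le(l\tau/s)$ with $\abs{\epsilon_l}=1$.
For fixed $w$, the $l$th term has frequency $\theta=l(1,w)$ in $t$, and $\theta$ determines both $l$ and $w$.
By Lemma~\ref{lemSpread}, its contribution has modulus $s^{-1/2}\cdot s\cdot K^{-1/2}\one_{E^*}(\alpha)$.
\end{proof}

Last, we need quadratic phases with compactly supported transforms.
Fix an even smooth function $A_1:\R\to[0,1]$ that equals $1$ for $\abs u\leq\frac12-2\delta$, vanishes for $\abs u\geq\frac12-\delta$, and has $k$th derivative $O(\delta^{-k})$ for $k\leq4$.
For $u\in\R^2$ put
\[
A(u)=A_1(u_1)A_1(u_2),\quad
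\psi_T(u)=A(u)e(T\abs u^2/2),\quad
V(u)=\frac1{(1+u_1^2)(1+u_2^2)}.
\]

\begin{lemma}\label{lemChirp}
For $T\geq\delta^{-9}$ there is a Schwartz function $\varphi_T$ on $\R^2$ with
\[
\abs{\widehat\varphi_T(\omega)}=T^{-1}A(\omega/T),\qquad
\abs{\varphi_T(u)-\psi_T(u)}\ll\delta^5V(u).
\]
\end{lemma}

\begin{proof}
Define $A_2$ on $\R$ by $\widehat A_2(\xi)=\widehat A_1(\xi)e(\xi^2/2T)$.
By Fresnel's integral, the transform of $A_2(u)e(Tu^2/2)$ is
\[
\frac{e(1/8)}{\sqrt T}\int\widehat A_2(\xi)\,e\Bigl(-\frac{(\omega-\xi)^2}{2T}\Bigr)d\xi
=\frac{e(1/8-\omega^2/2T)}{\sqrt T}A_1(\omega/T).
\]
The function $\widehat A_1$ and its first two derivatives are $O(\delta^{-4}(1+\xi^2)^{-2})$.
The function $e(\xi^2/2T)-1$ and its first two derivatives are $O((1+\xi^2)/T)$.
Hence $\widehat A_2-\widehat A_1$ and its second derivative have $L_1$ norm $O(\delta^5)$, and $\abs{A_2(u)-A_1(u)}\ll\delta^5/(1+u^2)$.
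Take $\varphi_T(u)=A_2(u_1)A_2(u_2)e(T\abs u^2/2)$.
\end{proof}

\section{Mahler measure and $L_q$ norms}\label{secResults}

\subsection{Polynomials with coefficients in $[-1,1]$}
Our construction first produces real coefficients of absolute value at most $1$.

\begin{theorem}\label{thmReal}
There is an absolute constant $c_1>0$ such that for every sufficiently large $n$ some polynomial $P$ of degree less than $n$, with coefficients in $[-1,1]$, satisfies
\[
\dbars{\abs P-\sqrt n}_2\leq\exp\bigl(-c_1(\log n)^{1/4}\bigr)\sqrt n,\qquad
\dbars P_\infty\leq\sqrt n\log^2n.
\]
\end{theorem}

\subsection{Littlewood polynomials}
Rounding these coefficients gives our main result, which includes \eqref{eqnHeadline}.

\begin{theorem}\label{thmLW}
There is an absolute constant $c>0$ such that for every sufficiently large $n$ some $f\in\mathfrak L_n$ has the following properties, where $\epsilon=\exp(-c(\log n)^{1/4})$.
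\begin{enumerate}[label=(\roman*)]
\item\label{partFlat}
We have $\dbars{\abs f-\sqrt n}_2\leq\epsilon\sqrt n$, and the merit factor of $f$ is at least $1/\epsilon$.
\item\label{partLq}
For $0<q\leq2$ we have $1-\epsilon\leq\dbars f_q/\sqrt n\leq1$, and for $q>2$ we have
\[
1\leq\frac{\dbars f_q}{\sqrt n}\leq1+2\epsilon^{2/q}\log^2n.
\]
\item\label{partMeasure}
The Mahler measure satisfies $M(f)\geq(1-\epsilon)\sqrt n$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem~\ref{thmReal}}\label{secProofReal}

We construct a single factor in Section~\ref{subsecFactor}, join $O(m)$ factors into an array in Section~\ref{subsecCycle}, and convert the array to a polynomial in Section~\ref{subsecOneVar}.

\subsection{A single factor}\label{subsecFactor}
Let $J=200m$, and let $s_1,\ldots,s_J$ be distinct primes in $(1/\delta,2/\delta)$.
Given integers $K_j$, $k_j$ and primes $p_j$, write
\[
W_j=\{0,\ldots,K_j-1\},\qquad G_j=\F_{s_j}^{2k_j}\times\F_{p_j}^2,
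\]
\[
W=\prod_{j=1}^JW_j,\qquad \Omega=\prod_{j=1}^J\bigl(\F_{s_j}^2\times G_j\bigr).
\]
We use coordinates $w_j\in W_j$, $t_j\in\F_{s_j}^2$ and $(z_j,v_j)\in G_j$.
A character $\alpha$ of $\Omega$ has corresponding components $\alpha_j=(\theta_j,\zeta_j,\mu_j)$.
Its \textit{level} $\Lambda(\alpha)$ is the largest $j$ for which $\theta_j$ is free with respect to $W_j$, or $0$ if there is no such $j$.
Finally, put
\[
g(u)=\one_{[0,1)}(u)+\frac\delta{1+u^2}.
\]

\begin{lemma}\label{lemFactor}
For an absolute positive integer $C_0$, there are integers $1\leq K_j\leq s_j$ and $1\leq k_j\leq C_0m$ for $j\leq J$, and primes
\[
(2/\delta)^{J+1}<p_1<\cdots<p_{J-1}<2^{C_0m^2},
\]
with the following property.
For every prime $p_J>2^{C_0m^2}$ there are real functions $X_1,\ldots,X_J$ on $\R^2\times W\times\Omega$, Schwartz in the variable $u\in\R^2$, and a number $h=1+O(J\sqrt\delta)$, such that:
\begin{enumerate}[label=(\alph*)]
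\item\label{facBound}
The sum $X=X_1+\cdots+X_J$ satisfies $\abs X\leq g(u_1)g(u_2)$.
\item\label{facSupport}
We have $\lvert\widehat X_j(\omega,\beta,\alpha)\rvert\leq h$, and this transform vanishes unless $\Lambda(\alpha)=j$, $\mu_j=0$ and $\abs\omega_\infty\leq(\frac12-\delta)p_j$.
\item\label{facFlat}
There is an exceptional set $\mathcal E_j$, containing a proportion $O(J\delta)$ of the characters with $\mu_j=0$, such that $\lvert\widehat X_j(\omega,\beta,\alpha)\rvert=h$ whenever $\Lambda(\alpha)=j$, $\mu_j=0$, $\alpha\notin\mathcal E_j$ and $\abs\omega_\infty\leq(\frac12-2\delta)p_j$.
\item\label{facLevels}
At least $1/10$ of all characters have level $1$, and a proportion at most $\delta$ have level $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define functions $x_j=b_jx_{j-1}+\Delta_j$ that approach $\pm1$.
The factor $b_j$ spreads the spectrum of $x_{j-1}$ over the vectors $\theta_j$ that are not free, and the increment $\Delta_j$ fills the free ones.

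\smallskip
\textit{Step 1: Fibers.}
Once $K_j$, $k_j$ and $p_j$ have been chosen, we apply Lemma~\ref{lemSpread} to $G_j$ and $\Gamma_j=\prod_{i=j}^J\F_{s_i}$; its hypothesis is checked in Step~2.
This gives $E_j$, $E_j^*$ and $Y_j=(Y_{j,j},\ldots,Y_{j,J})$.
Put
\[
\tau_j=(1,w_j)\cdot t_j+Y_{j,j}(z_j,v_j),\qquad
b_j=\one_{E_j}(z_j,v_j)\leg{\tau_j}{s_j}.
\]
A \textit{label} at stage $j$ is a pair $\lambda=(\theta,\zeta)\in\F_{s_j}^2\times\F_{s_j}^{2k_j}$ with $\theta$ free.
It defines the $\F_{s_j}$-valued variable
\[
y_j^\lambda=\theta\cdot t_j+\zeta\cdot z_j+\sum_{i<j}Y_{i,j}(z_i,v_i).
\]
A \textit{fiber} of depth $j$ is a set $U$ defined by conditions
\[
(z_i,v_i)\in E_i,\quad w_i=w_i^*,\quad\tau_i=\tau_i^*,\quad y_i^{\lambda_i}=y_i^*\qquad(1\leq i\leq j),
\]
where the starred quantities are constants and $\lambda_i=(\theta_i^*,\zeta_i^*)$ is a label at stage $i$.
The vectors $(1,w_i^*)$ and $\theta_i^*$ form a basis of $\F_{s_i}^2$, so the last two conditions determine $t_i$ from the other variables.
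Thus the density of $U$ lies between $(1-2J\delta)\nu_j$ and $\nu_j$, where
\[
\nu_j=\prod_{i\leq j}(K_is_i^2)^{-1}.
\]

Let $U$ be a fiber of depth $j-1$, let $w^*\in W_j$, and let $\lambda$ be a label at stage $j$.
Consider
\begin{equation}\label{eqnPiece}
\one_U\,\one_{w_j=w^*}\,e(\pm y_j^\lambda/s_j)
\end{equation}
as a function of the finite variables with index at most $j$.
We claim that its transform vanishes unless $\alpha_j=(\pm\lambda,0)$.
In that case, for a proportion at least $1-2J\delta$ of the tuples $(\alpha_i)_{i<j}$ it has modulus
\begin{equation}\label{eqnPieceHeight}
(\nu_{j-1}/K_j)^{1/2}s_j^{k_j+1}p_j
\end{equation}
for all $\beta$, and for the other tuples it vanishes.

To see this, for each $i<j$ write the indicator of the conditions on $\tau_i$ and $y_i^{\lambda_i}$ as
\[
s_i^{-2}\sum_{l,l'\in\F_{s_i}}e\Bigl(\frac{l(\tau_i-\tau_i^*)+l'(y_i^{\lambda_i}-y_i^*)}{s_i}\Bigr).
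\]
The frequency in $t_i$ is $l(1,w_i^*)+l'\theta_i^*$, which determines $(l,l')$.
So exactly one term of the full expansion contributes at any given $(\theta_i)_{i<j}$.
This term is a product of functions of the separate variables $w_i$, $t_i$ and $(z_i,v_i)$.
For $i<j$, its factor on $G_i$ is a character of $G_i$ times $\one_{E_i}\gamma(Y_i)$.
Here $\gamma$ is nontrivial, because $Y_{i,j}$ occurs with coefficient $\pm1$.
By Lemma~\ref{lemSpread}, index $i$ contributes the modulus $K_i^{-1/2}s_i^{-1}$ when $(\zeta_i,\mu_i)$ lies in a certain translate of $E_i^*$, and $0$ otherwise.
In $(t_j,z_j,v_j)$ the term is the character $(\pm\lambda,0)$, so index $j$ contributes $K_j^{-1/2}s_j^{k_j+1}p_j$.
This proves the claim.

\smallskip
\textit{Step 2: The recursion.}
Integrals below use Lebesgue measure on $[0,1)^2$ and the uniform probability measure in the finite variables.
All squares are half-open and parallel to the axes.

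At stage $j$ we produce a function $x_j$ of $u$ and the finite variables with index at most $j$.
We also produce a family of pairwise disjoint \textit{atoms} $Q\times U$ of depth $j$, where $Q\subseteq[0,1)^2$ is a square of side $\rho_j$ and $U$ is a fiber of depth $j$.
We maintain three properties: $\abs{x_j}\leq1$, $x_j=0$ for $u\notin[0,1)^2$, and $x_j$ varies by at most $\delta$ on each atom of depth $j$.
To begin, let $x_0=0$ and tile $[0,1)^2$ by squares of side $\rho_0=(\delta/2)^{J+2}$.

Suppose that stage $j-1$ is complete.
Give each atom of depth $j-1$ the amplitude $r=\frac12(1-\sup\abs{x_{j-1}})$, the supremum being over that atom, and call the atom \textit{active} if $r\geq\delta$.
Put
\[
\eta_j=\tfrac12\rho_{j-1}^2\nu_{j-1}\sum_{\text{active}}r^2.
\]
Then $\eta_1=1/8$, and $\eta_j\leq1/4$ because the atoms are disjoint.
Starting from $h_0^2=1/(8(s_1-1))$, define
\[
K_j=\left\lfloor\frac{s_jh_{j-1}^2}{h_{j-1}^2+\eta_j}\right\rfloor,\qquad
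h_j^2=\frac{s_j}{K_j}h_{j-1}^2.
\]
We have $K_1=1$ and $h_1^2=h_0^2+\eta_1>1/8$, and so $s_j/3-1\leq K_j\leq s_j$ for $j\geq2$.
Consequently
\begin{equation}\label{eqnHeights}
h_{j-1}^2+\eta_j\leq h_j^2\leq(1+O(\delta))(h_{j-1}^2+\eta_j),
\end{equation}
and in particular $1/8\leq h_j^2\leq J$.

Let $k_j$ be the least integer for which
\begin{equation}\label{eqnEll}
\ell_j:=2h_j(K_j/\nu_{j-1})^{1/2}s_j^{-k_j-1}\leq\delta^2\rho_{j-1}.
\end{equation}
Then $\ell_j>\delta^3\rho_{j-1}/2$.
For $j<J$, choose a prime $p_j\in(\delta^{-9}/\ell_j,2\delta^{-9}/\ell_j]$.
For $j=J$, allow any prime $p_J>\delta^{-9}/\ell_J$.
Set $\rho_j=\delta^2/p_j$.

These choices give $\rho_j<\rho_{j-1}$, and $p_j\geq2p_{j-1}$ for $j\geq2$.
Both $s_j^{k_j+1}$ and $p_j$ exceed $1/\rho_0$, so $s_j^{k_j}$ and $p_j$ exceed $(2/\delta)^{J+1}$.
Since $\abs{\Gamma_j}\leq(2/\delta)^J$, Lemma~\ref{lemSpread} applies.
For $j<J$ we also have $\rho_j\geq\delta^{15}\rho_{j-1}$.
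Hence $1/\ell_j=2^{O(m^2)}$ for all $j\leq J$, and \eqref{eqnEll} gives $k_j=O(m)$.
This yields the constant $C_0$.
Note that no $K_j$ or $k_j$ depends on $p_J$.

For each active atom $Q\times U$, pack $Q$ with $\lfloor\rho_{j-1}/\ell\rfloor^2$ disjoint squares $Q'$ of side $\ell=\ell_j/r$.
Since $2\ell_j\leq\ell\leq\ell_j/\delta\leq\delta\rho_{j-1}$, they cover a proportion at least $1-2\delta$ of $Q$.
The sets $Q'\times(U\cap\{w_j=w^*\})$ with $w^*\in W_j$ are the \textit{cells} of stage $j$.
Twice the number of cells lies between $1-2\delta$ and $1$ times
\[
\frac{2K_j\rho_{j-1}^2}{\ell_j^2}\sum_{\text{active}}r^2=s_j^{2k_j+2}\frac{\eta_j}{h_j^2}.
\]
By \eqref{eqnHeights},
\[
\frac{\eta_j}{h_j^2}\leq1-\frac{K_j}{s_j}\leq\frac{\eta_j}{h_j^2}+O(\delta).
\]
In view of \eqref{eqnFree}, we can therefore give each cell a label $\lambda$ so that the pairs $\{\lambda,-\lambda\}$ are disjoint and contain all but $O(\delta s_j^{2k_j+2})$ of the labels.
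Writing $u^*$ for the center of $Q'$ and $T=\ell p_j\geq\delta^{-9}$, define
\begin{equation}\label{eqnDelta}
\Delta_j=\sum_{\text{cells}}r\,\one_U\,\one_{w_j=w^*}\operatorname{Re}\Bigl(\psi_T\Bigl(\frac{u-u^*}\ell\Bigr)e(y_j^\lambda/s_j)\Bigr),
\end{equation}
and put $x_j=b_jx_{j-1}+\Delta_j$.
Each summand is supported on its cell and bounded by $r$, so $\abs{x_j}\leq1$.

To form the atoms of depth $j$, pack the square $Q'$ of each cell with a maximal grid of squares of side $\rho_j$.
Pair each of these with the $s_j^2$ fibers of depth $j$ that extend $U$ and use the cell's $w^*$ and $\lambda$.
The new atoms are disjoint and cover all but a proportion $O(\delta)$ of each active atom.
A new atom lies in one cell of each stage $i\leq j$, and $b_i$ and that cell's variable $y_i^\lambda$ are constant on it.
So on the atom $x_j$ depends only on $u$, with gradient $O(p_1+\cdots+p_j)=O(p_j)$.
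It therefore varies by $O(\delta^2)$, and the recursion continues.

\smallskip
\textit{Step 3: The value of $h$.}
Let $\Phi(x)=\sqrt{1-x^2}$.
Let $I_j$ and $I_j'$ be the integrals of $\Phi(x_j)$ over the union of the atoms of depth $j$ and over its complement.

Within a cell of stage $j$, fix every variable except $t_j$, and suppose that $(z_j,v_j)\in E_j$ and $A((u-u^*)/\ell)=1$.
These two conditions exclude a set of measure $O(\delta)$.
As $t_j$ varies, $(\tau_j,y_j^\lambda)$ is uniform on $\F_{s_j}^2$.
So, given $\tau_j$, the increment $\Delta_j$ has mean $0$ and mean square $r^2/2$.
Put $x=x_{j-1}$.
Then $2r\leq1-\abs x\leq2r+\delta\leq3r$.
Hence $\Phi(x)\leq\sqrt{6r}$, and $\Phi''\leq-(8r)^{-3/2}$ within distance $r$ of $\pm x$.
By Taylor's theorem, the mean of $\Phi(x_j)$ given any $\tau_j\neq0$ is at most
\[
\Phi(x)-\tfrac14r^2(8r)^{-3/2}\leq\bigl(1-\tfrac1{250}\bigr)\Phi(x).
\]
It follows that $I_j\leq(1-\frac1{250})I_{j-1}+O(\delta)$.

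Outside the active atoms of depth $j-1$ we have $x_j=\pm x_{j-1}$, except on a set of measure $O(\delta)$.
On an inactive atom, $1-\abs{x_{j-1}}\leq3\delta$.
Hence $I_j'\leq I_{j-1}'+O(\sqrt\delta)$.
Since $I_0=1$, $I_0'=0$ and $J=200m$, we obtain
\[
0\leq\int(1-x_J^2)\leq I_J+I_J'\ll J\sqrt\delta.
\]
Averaging over $t_j$ also shows that $\int b_jx_{j-1}\Delta_j=0$ and $\int\Delta_j^2=\eta_j+O(J\delta)$.
Thus $\int x_j^2=\int x_{j-1}^2+\eta_j+O(J\delta)$, and so $\sum_j\eta_j=1+O(J\sqrt\delta)$.
By \eqref{eqnHeights}, the number $h:=h_J$ is $1+O(J\sqrt\delta)$.

\smallskip
\textit{Step 4: The functions $X_j$.}
Define $\widetilde\Delta_j$ by replacing $\psi_T$ with $\varphi_T$ in \eqref{eqnDelta}, and put
\[
X_j=\widetilde\Delta_j\,b_{j+1}\cdots b_J.
\]
Fix the finite variables.
The cells of stage $j$ with $\one_U\one_{w_j=w^*}=1$ then have disjoint squares $Q'$, with sides between $2\ell_j$ and $L=\ell_j/\delta\leq1$.
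By Lemma~\ref{lemChirp},
\[
\lvert\widetilde\Delta_j-\Delta_j\rvert
\ll\delta^5\sum_{Q'}V\Bigl(\frac{u-u^*}L\Bigr)
\ll\frac{\delta^5}{\ell_j^2}\int_{[0,1)^2}V\Bigl(\frac{u-u'}L\Bigr)du'
\ll\delta^3V(u).
\]
Since $x_J=\sum_j\Delta_jb_{j+1}\cdots b_J$, we get $\abs{X-x_J}\leq\delta^2V(u)$, which implies \ref{facBound}.

Each cell contributes two conjugate terms to $\widetilde\Delta_j$, each a function of $u$ times a function \eqref{eqnPiece}.
Distinct terms have distinct frequencies $\alpha_j$.
By Lemma~\ref{lemChirp}, \eqref{eqnPieceHeight} and \eqref{eqnEll}, wherever the transform of \eqref{eqnPiece} is nonzero the transform of the term has modulus
\[
\frac r2\cdot\frac{\ell^2}TA\Bigl(\frac{\ell\omega}T\Bigr)\cdot(\nu_{j-1}/K_j)^{1/2}s_j^{k_j+1}p_j=h_jA(\omega/p_j).
\]
The factors $b_i$ with $i>j$ involve separate variables.
By Lemma~\ref{lemLegendre}, $\widehat b_i$ vanishes when $\theta_i$ is free.
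Otherwise it has modulus $\sqrt{s_i/K_i}=h_i/h_{i-1}$, except on a set of density $O(\delta)$ where it vanishes.
Together with the count of unused labels and the claim in Step~1, this proves \ref{facSupport} and \ref{facFlat}.

Finally, $K_1=1$, so level $0$ has proportion at most $1/s_1<\delta$.
By \eqref{eqnFree}, level $1$ has proportion at least
\[
(1-\delta)^J\prod_{j=2}^J\frac{K_j}{s_j}=(1-\delta)^J\frac{h_1^2}{h^2}\geq\frac1{10}.\qedhere
\]
\end{proof}

\subsection{A cycle of factors}\label{subsecCycle}
Let $B=C_0m+2$.
From now on the index $i$ runs over $\Z/B\Z$.
Choose $BJ$ distinct primes $s_j^{(i)}$ in $(1/\delta,2/\delta)$, and apply Lemma~\ref{lemFactor} for each $i$, marking the resulting objects with a superscript $(i)$.

For $\bn=(\bn_i)\in(\Z^2)^B$, let $a^{(i)}(\bn)\in\Omega^{(i)}$ be the point with coordinates
\[
t_j=\bn_{i+1}\bmod s_j^{(i)},\qquad
z_j=\bigl(\bn_{i+2},\ldots,\bn_{i+1+k_j^{(i)}}\bigr)\bmod s_j^{(i)},
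\]
\[
v_j=\bn_i\bmod p_j^{(i)}.
\]
No $\bn_i$ is reduced twice modulo the same prime.
Let $L_i$ be the product of the primes modulo which $\bn_i$ is reduced.
By the Chinese remainder theorem, these maps give an isomorphism from $\prod_i(\Z/L_i\Z)^2$ onto $\prod_i\Omega^{(i)}$.
For $\bc\in(\Z^2)^B$, the character $e(\sum_i\bc_i\cdot\bn_i/L_i)$ thus corresponds to a tuple of characters $\alpha^{(i)}(\bc)$.
The component dual to the residue of $\bn_i$ modulo a prime is a fixed unit times $\bc_i$ modulo that prime.

Define the array
\[
\mathcal X(\bn,w)=\prod_iX^{(i)}\bigl(\bn_i/L_i,\,w^{(i)},\,a^{(i)}(\bn)\bigr)
\]
for $w=(w^{(i)})\in\prod_iW^{(i)}$, and extend it by $0$ to all $w\in(\Z^J)^B$.
Put
\[
F(\xi,\beta)=\sum_{\bn,w}\mathcal X(\bn,w)e(-\xi\cdot\bn-\beta\cdot w),\qquad
N=\prod_iL_i^2\,\lvert W^{(i)}\rvert,
\]
where $\xi=(\xi_i)\in([0,1)^2)^B$, and let $H=\prod_ih^{(i)}=1+O(m^2\sqrt\delta)$.

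\begin{lemma}\label{lemCycle}
We have $\abs F\leq JH\sqrt N$ everywhere.
Let $\bd_i=\lfloor L_i\xi_i\rfloor$, taken coordinatewise.
For all but a proportion $O(e^{-m/200})$ of the tuples in $\prod_i\{0,\ldots,L_i-1\}^2$, we have $\abs{F(\xi,\beta)}=H\sqrt N$ whenever $(\bd_i)$ equals that tuple.
\end{lemma}

\begin{proof}
Expand each $X^{(i)}$ in characters of $\Omega^{(i)}$ and apply Poisson summation in each $\bn_i$.
Since $\prod_i\lvert\Omega^{(i)}\rvert=\prod_iL_i^2$, this gives
\begin{equation}\label{eqnPoisson}
F(\xi,\beta)=\sqrt N\sum_{\bj}\sum_{\bc\in(\Z^2)^B}\prod_i\widehat X^{(i)}_{j_i}\bigl(L_i\xi_i-\bc_i,\,\beta^{(i)},\,\alpha^{(i)}(\bc)\bigr),
\end{equation}
where $\bj=(j_i)$ runs over $\{1,\ldots,J\}^B$.

Fix $\bj$.
By Lemma~\ref{lemFactor}\ref{facSupport}, in a nonzero term $\bc_i$ is divisible by $p=p_{j_i}^{(i)}$, and $\abs{\bd_i-\bc_i}_\infty\leq(\frac12-\delta)p+1<p/2$.
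Thus only one $\bc$ can contribute, namely $\bc_i=\bd_i-\br_i$, where $\br_i$ is the least absolute residue of $\bd_i$ modulo $p$.

The level of $\alpha^{(i)}(\bc)$ depends only on $\bc_{i+1}$ modulo $S_i=\prod_js_j^{(i)}$.
Denote it by $\Psi_i(j_{i+1})$.
This defines a map $\Psi_i:\{1,\ldots,J\}\to\{0,\ldots,J\}$ that depends only on $\bd_{i+1}$.
The term belonging to $\bj$ vanishes unless
\[
j_i=\Psi_i(j_{i+1})\quad\text{for every }i.
\]
Call such a vector $\bj$ \textit{admissible}, and let $Z$ be the number of admissible vectors.
An admissible vector is determined by any one of its coordinates.
Hence $Z\leq J$, which proves the first assertion.
It also follows that two distinct admissible vectors differ in every coordinate.

Now let the $\bd_i$ be independent and uniformly distributed, so that the maps $\Psi_i$ are independent.
Let $\pi_i(k)$ be the proportion of characters of $\Omega^{(i)}$ with level $k$.
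For $j\neq j'$, let $\br$ and $\br'$ be the least absolute residues of $\bd_{i+1}$ modulo $p_j^{(i+1)}$ and $p_{j'}^{(i+1)}$.
Then $\br$, $\br'$ and $\bd_{i+1}\bmod S_i$ are independent and uniform.
In particular, $\mathbb P(\Psi_i(j)=k)=\pi_i(k)$.
Since $S_i\leq\delta p_j^{(i+1)}$, the vector $\br-\br'$ lies in any given class modulo $S_i$ with probability at most $(1+\delta)^2S_i^{-2}$.
So the pair $(\bd_{i+1}-\br,\bd_{i+1}-\br')$ lies in any given class with probability at most $(1+\delta)^2S_i^{-4}$, and
\[
\mathbb P\bigl(\Psi_i(j)=k,\ \Psi_i(j')=k'\bigr)\leq(1+\delta)^2\pi_i(k)\pi_i(k').
\]
Using Lemma~\ref{lemFactor}\ref{facLevels}, we conclude that
\begin{align*}
\mathbb E(Z)&=\prod_i(1-\pi_i(0))\geq1-B\delta,\\
\mathbb E(Z(Z-1))&\leq\prod_i\Bigl((1+\delta)^2\sum_{k\neq k'}\pi_i(k)\pi_i(k')\Bigr)
\leq\bigl(0.99(1+\delta)^2\bigr)^B\leq e^{-m/200}.
\end{align*}
As $\one_{Z=1}\geq Z-Z(Z-1)$, we have $Z=1$ with probability $1-O(e^{-m/200})$.

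It remains to check that the surviving term usually has full size.
For fixed $\bj$, the characters $\alpha^{(i)}(\bc)$ and the residues $\br_i$ are all independent, and they are uniform subject to $\mu_{j_i}^{(i)}=0$.
Say that $i$ \textit{fails} if $\alpha^{(i)}(\bc)\in\mathcal E_{j_i}^{(i)}$ or $\abs{\br_i}_\infty>(\frac12-2\delta)p_{j_i}^{(i)}-1$.
The probability that $\bj$ is admissible and $i$ fails is
\[
O(J\delta)\prod_{i'\neq i}\pi_{i'}(j_{i'}).
\]
Summing over $\bj$ and $i$ gives $O(BJ^2\delta)$.
If $Z=1$ and no index fails for the admissible vector, then \eqref{eqnPoisson} and Lemma~\ref{lemFactor}\ref{facFlat} give $\abs F=H\sqrt N$.
\end{proof}

\subsection{Passing to one variable}\label{subsecOneVar}
List the coordinates of $(\bn,w)$ as $y_1,\ldots,y_R$, where $R=B(J+2)\ll m^2$.
Let $D_r$ be the length attached to $y_r$, that is, the relevant $L_i$ or $K_j^{(i)}$.
Put $N_r=D_1\cdots D_{r-1}$.
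The map $y\mapsto\sum_rN_ry_r$ takes the box $\prod_r\{0,\ldots,D_r-1\}$ bijectively onto $\{0,\ldots,N-1\}$.
For $k\in\Z$, let $a_k$ be the sum of $\mathcal X(y)$ over all $y\in\Z^R$ with $\sum_rN_ry_r=k$.
Then
\[
F^*(u):=\sum_{k\in\Z}a_ke(-ku)=F(\{N_1u\},\ldots,\{N_Ru\}).
\]
For $u$ uniform in $[0,1)$, the integers $\lfloor D_r\{N_ru\}\rfloor$ are the digits of $u$ in a mixed radix, so they are independent and uniform.
Lemma~\ref{lemCycle} therefore yields
\begin{equation}\label{eqnFstar}
\dbars{F^*}_\infty\ll m\sqrt N,\qquad
\bigl\lVert\abs{F^*}-\sqrt N\bigr\rVert_2\ll me^{-m/400}\sqrt N.
\end{equation}

By Lemma~\ref{lemFactor}\ref{facBound}, $\abs{\mathcal X(y)}\leq\prod_rg(y_r/D_r)$.
Also $\sum_{l\in\Z}g(u+l)\leq1+5\delta$ for every real $u$.
Given $k$ and $y_1,\ldots,y_{r-1}$, the equation $\sum_rN_ry_r=k$ confines $y_r$ to one class modulo $D_r$.
Hence
\[
\abs{a_k}\leq\kappa:=(1+5\delta)^R=1+O(m^2\delta).
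\]
The sum of $\prod_rg(y_r/D_r)$ is at most $\kappa N$ over $\Z^R$ and at least $N$ over the box.
So $\sum_{k\notin[0,N)}\abs{a_k}\leq(\kappa-1)N$, and $\sum_{k\notin[0,N)}a_k^2\ll m^2\delta N$.

The polynomial $P(x)=\kappa^{-1}\sum_{k=0}^{N-1}a_kx^k$ has coefficients in $[-1,1]$.
From \eqref{eqnFstar}, Parseval's formula, and the bound $O(\log N)$ for the $L_1$ norm of the Dirichlet kernel, we obtain
\begin{equation}\label{eqnP}
\dbars P_\infty\ll m\sqrt N\log N,\qquad
\bigl\lVert\abs P-\sqrt N\bigr\rVert_2\ll e^{-m/500}\sqrt N.
\end{equation}

We finish by adjusting the length.
For $i\neq1$ choose $p_J^{(i)}\leq2^{C_0m^2+1}$, and leave $p=p_J^{(1)}$ free.
Then $N=N_0p^2$, where $N_0$ does not depend on $p$.
Since
\[
N=\prod_i\prod_{j=1}^JK_j^{(i)}\bigl(s_j^{(i)}\bigr)^{2k_j^{(i)}+2}\bigl(p_j^{(i)}\bigr)^2,
\]
we have $N_0\leq2^{C_1m^4}$ for an absolute constant $C_1$.

Given a large $n$, let $m$ be the largest integer with $2^{C_1m^4}\leq\sqrt n$, so that $m\asymp(\log n)^{1/4}$.
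Put $x=\sqrt{n/N_0}\geq n^{1/4}$.
The prime number theorem, with its classical relative error $O(\exp(-c_0\sqrt{\log x}))$, provides a prime $p\in[(1-e^{-m})x,x]$.
This prime exceeds $2^{C_0m^2}$, and it gives $(1-2e^{-m})n\leq N\leq n$.
Theorem~\ref{thmReal} now follows from \eqref{eqnP}.
\qed

\section{Proof of Theorem~\ref{thmLW}}\label{secProofLW}

Let $P(x)=\sum_{k<n}a_kx^k$ be given by Theorem~\ref{thmReal}.
Write $\epsilon_1=\exp(-c_1(\log n)^{1/4})$ and take $c=c_1/4$, so that $\epsilon=\epsilon_1^{1/4}$.

Choose independent random signs with means $a_k$, and let $f_0\in\mathfrak L_n$ have these signs as coefficients.
The sum of their variances is $n-\dbars P_2^2\leq2\epsilon_1n$.
Bernstein's probability inequality states that a sum of independent centered real variables, each bounded by $2$ and with total variance at most $v$, exceeds $t$ in absolute value with probability at most $2\exp(-t^2/(2v+4t/3))$.
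Apply it with $t=\sqrt{\epsilon_1n}\log n$ to the real and imaginary parts of $f_0-P$ at the $20n$th roots of unity.
A union bound and the inequality $\dbars{(f_0-P)'}_\infty\leq n\dbars{f_0-P}_\infty$ show that some choice of signs has
\[
\dbars{f_0-P}_\infty\leq4\sqrt{\epsilon_1n}\log n.
\]

Let $d=\lceil4\log_2n\rceil$, and let $\mathcal F$ be the set of the $2^d$ polynomials in $\mathfrak L_n$ that agree with $f_0$ in all coefficients of index at least $d$.
For large $n$, every $f\in\mathcal F$ satisfies
\begin{equation}\label{eqnRounded}
\dbars{\abs f-\sqrt n}_2\leq\epsilon_1^{1/3}\sqrt n,\qquad
\dbars f_\infty\leq2\sqrt n\log^2n.
\end{equation}

For part~\ref{partMeasure} we select a member of $\mathcal F$ that is rarely very small.
For $z\in\mathbb C$ and $t>0$, the set of $u\in[0,1]$ with $\abs{e(u)-z}<t$ has measure $O(t)$.
By factoring, any nonzero $Q\in\Z[x]$ of degree at most $D\geq1$ therefore satisfies
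\begin{equation}\label{eqnSmall}
\operatorname{meas}\{u:\abs{Q(e(u))}<t^D\}\ll Dt\quad(0<t\leq1),\qquad
\dbars{\log^-\abs Q}_2\ll D,
\end{equation}
where $\log^-y=\max(0,-\log y)$.
There are at most $3^d$ nonzero differences of members of $\mathcal F$, each of degree less than $d$.
Taking $t=8^{-d}$, we see that all of them have modulus at least $8^{-d^2}$ outside a set of measure $O(2^{-d})$.
At any point outside that set, at most one member of $\mathcal F$ has modulus less than $8^{-d^2}/2$.
So for some $f\in\mathcal F$ the set $\mathcal S$ where $\abs f<8^{-d^2}/2$ has measure $O(2^{-d})=O(n^{-4})$.
Fix this $f$.

We split the integral of $\log^-(\abs f/\sqrt n)$ into three parts.
By \eqref{eqnSmall} and Cauchy--Schwarz, $\mathcal S$ contributes $O(1/n)$.
By \eqref{eqnRounded}, the set where $8^{-d^2}/2\leq\abs f<\sqrt n/2$ has measure $O(\epsilon_1^{2/3})$, so it contributes $O(\epsilon_1^{2/3}\log^2n)$.
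Elsewhere the integrand is at most $2\abs{\abs f/\sqrt n-1}$, which contributes $O(\epsilon_1^{1/3})$.
Hence $\log(M(f)/\sqrt n)\geq-O(\epsilon_1^{1/3})$, and part~\ref{partMeasure} follows.

The first assertion of part~\ref{partFlat} is contained in \eqref{eqnRounded}.
The second holds because
\[
\dbars f_4^4-n^2=\bigl\lVert\abs f^2-n\bigr\rVert_2^2
\leq\bigl(\dbars f_\infty+\sqrt n\bigr)^2\epsilon^2n\leq\epsilon n^2.
\]
In part~\ref{partLq}, the range $q\leq2$ follows from $M(f)\leq\dbars f_q\leq\sqrt n$.
For $q>2$, put $\phi=\abs f/\sqrt n-1$.
Then
\[
1\leq\frac{\dbars f_q}{\sqrt n}\leq1+\dbars\phi_2^{2/q}\dbars\phi_\infty^{1-2/q}\leq1+2\epsilon^{2/q}\log^2n.
\]
This completes the proof.
\qed

\section{The question of a power saving}\label{secFuture}

For complex unimodular coefficients, the rate of Beller and Newman \cite{BN} saves a power of $n$.
The natural remaining question is whether
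\[
\max_{f\in\mathfrak L_n}\frac{M(f)}{\sqrt n}\geq1-n^{-c}
\]
for some $c>0$ and all large $n$.
We have neither proved nor disproved this.

Our construction reaches accuracy $e^{-cm}$ at length $\exp(O(m^4))$, whereas a power saving requires length $\exp(O(m))$.
The exponent $4$ arises as follows.
Each stage of Lemma~\ref{lemFactor} refines the atoms by a factor $2^{O(m)}$, so stage $j$ uses a group of order $2^{O(m^2)}$.
A factor has $O(m)$ stages, and the cycle has $O(m)$ factors.
Any method of sharing these groups among many stages, or among many factors, could improve the exponent $1/4$.

\end{document}
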